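\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cF}{{\cal F}}
\newcommand{\ha}{\hat\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\QED}{\hfill$\square$}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\rem}[1]{\bigskip\noindent{\em Remark #1:}}

\begin{document}

\begin{center}
{\Large\bf The non-stationary elliptic Calogero-Sutherland equation
and Montonen-Olive duality on the four-sphere}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For every irreducible reduced root system we construct a single-valued
solution of the non-stationary elliptic Calogero-Sutherland (eCS)
equation and of its complex conjugate. We prove that $\tau\to-1/\tau$
maps it to the corresponding solution for the dual root system. From
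this we derive Montonen-Olive duality for the partition function of
${\cal N}=2^*$ gauge theory on the round or squashed four-sphere. For
every simple group the instanton series converges at all couplings, and
the partition functions of the group and of its Langlands dual agree at
dual couplings, up to an explicit elementary factor. The result is exact
in the mass and includes the exceptional groups.
\end{abstract}

\section{Background and result}

The non-stationary eCS equation is a heat equation in which the modulus
$\tau$ of the elliptic potential serves as time. Let $R$ be an
irreducible reduced root system in a Euclidean space $V$ of dimension
$\ell$, with Weyl group $W$ and positive roots $R_+$. Put
$n_\alpha=2/\alpha^2$ and $\alpha^\vee=n_\alpha\alpha$. We do not
normalize the root lengths, so that $R$ and $R^\vee$ are on the same
footing. For $x,a\in V_{\mathbb C}$ and $t=\im\tau>0$ we write
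$z^a=e^{2\pi i a\cdot x}$ and $q^d=e^{2\pi i\tau d}$. An affine root
$\ha=(\alpha,s)\in R\times\Z$ is positive if $s>0$, or if $s=0$ and
$\alpha\in R_+$. With $y^{\ha}=z^{\alpha^\vee}q^{n_\alpha s}$ the
equation is $L_R\psi=0$, where
\begin{equation}\label{L}
L_R=\frac{k}{2\pi i}\frac{\partial}{\partial\tau}
-\frac1{8\pi^2}\nabla_x^2-\lambda(\lambda-1)U,\qquad
U=\sum_{\ha>0}\frac{n_\alpha\,y^{\ha}}{(1-y^{\ha})^2}.
\end{equation}
In terms of the Weierstrass function and the Eisenstein series $E_2$,
\begin{equation}\label{wp}
-U=\sum_{\alpha\in R_+}n_\alpha\Bigl[\frac1{4\pi^2}
\wp(\alpha^\vee\!\cdot x\,|\,1,n_\alpha\tau)+\frac1{12}E_2(n_\alpha\tau)\Bigr].
\end{equation}
We write $x=u+\tau v$ with $u,v\in V$. The poles of $U$ lie on the {\em
mirrors} $\{\alpha^\vee\!\cdot u\in\Z,\ \alpha\cdot v\in\Z\}$. For simply
laced $R$ this operator goes back to \cite{B,EK}. In the other cases
(\ref{wp}) is the twisted potential of \cite{DP}.

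For $R=A_{N-1}$, Langmann \cite{L} found products of theta functions
which solve this equation, or intertwine two such equations, at special
levels $k$. He proposed to read his results as Ward identities of a
conformal field theory on the torus. Such a theory should have
single-valued correlation functions which are modular. We construct such
a function for every $R$ and every $k>0$, and we use it to prove the
duality of Montonen and Olive \cite{MO,GNO} for the sphere partition
function of four-dimensional ${\cal N}=2^*$ gauge theory. We describe
this application first.

Let $G$ be the simply connected complex group with root system $R$ and
dual Coxeter number $h^\vee$. Framed $G$-instantons of charge $d$ form a
smooth variety ${\rm Bun}_d$ of dimension $2h^\vee d$. The maximal torus
of $G$ and the two rotations of ${\mathbb C}^2$ act on it, with
equivariant parameters $a,\eps_1,\eps_2$. Nekrasov's partition function
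with adjoint matter of mass $m$ is the equivariant integral of the Chern
polynomial of the tangent bundle \cite{N}. Since instantons can shrink
to points, this needs a definition, and we use one which applies to all
groups. The space ${\rm Bun}_d$ is the complement of a normal crossing
divisor in a smooth stack $\cM_d$ of stable maps (Appendix~B). We set
\begin{equation}\label{Zd}
Z_d=\int_{\cM_d}\prod_j(w_j-m),\qquad
Z_R(a,\tau)=\sum_{d\ge0}q^{nd}Z_d,\qquad n=\min_\alpha n_\alpha,
\end{equation}
where the $w_j$ are the Chern roots of the logarithmic tangent bundle
and the integral is defined by localization. The integrand is the
equivariant form of the Chern-Schwartz-MacPherson class of ${\rm Bun}_d$
\cite{Al}. Geometry enters our proofs only through the following
recursion, which the reader may also take as the definition of $Z_R$.

\head{Proposition:} {\it Let $\eps_2/\eps_1$ be positive and irrational.
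The $Z_d$ are the unique rational functions of $a$ with the following
properties. One has $Z_0=1$, and $Z_d\to0$ along generic rays
$a\to\infty$ for $d\ge1$. All poles are simple and lie on hyperplanes
$\eta:=\alpha\cdot a+r\eps_1+s\eps_2=0$ with $\alpha\in R$ and integers
$r,s\ge1$. On such a hyperplane,
\begin{equation}\label{rec}
\eta\,Z_R(a,\tau)\Big|_{\eta=0}=q^{rsn_\alpha}\,
\frac{\prod_{w\in H}(w-m)}{\prod_{w\in H,\,w\ne0}w}\;Z_R(a',\tau),
\qquad a'=a+r\eps_1\alpha^\vee,
\end{equation}
where $H$ is the finite multiset of linear forms, containing $0$ once,
defined by
\begin{equation}\label{H}
\sum_{w\in H}e^w=\frac{\sum_{\beta\in R}(e^{\beta\cdot a}-e^{\beta\cdot a'})}
{(1-e^{-\eps_1})(1-e^{-\eps_2})}.
\end{equation}}

The $Z_d$ are homogeneous of degree zero, and from now on
$(\eps_1,\eps_2,m)=(1,k,\lambda)$. Let $\Gamma_2$ be Barnes' double Gamma
function with periods $1$ and $k$. It has no zeros, its poles are at
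$-r-sk$ with integers $r,s\ge0$, and
$\Gamma_2(\xi)=\Gamma(\xi)\Gamma_2(\xi+k)/\sqrt{2\pi}$. Put
$\Upsilon(\xi)=1/[\Gamma_2(\xi)\Gamma_2(1+k-\xi)]$. The sphere partition
function of Pestun \cite{P}, in the squashed form of \cite{HH}, is
\begin{equation}\label{S}
\cS_R(\tau)=\int_{iV}\mu_R(a)\,e^{2\pi ta^2/k}\,
Z_R(a,\tau)Z_R(a,-\bar\tau)\,da,\qquad
\mu_R(a)=\prod_{\alpha\in R}\frac{\Upsilon(\alpha\cdot a)}{\Upsilon(\alpha\cdot a+\lambda)}.
\end{equation}
Here and below $da$ is Lebesgue measure in $\im a$.

\head{Theorem 1:} {\it Let $k>0$ and $0<\re\lambda<1+k$. The series
$Z_R(a,\tau)$ converges for all $a\in iV$ and $\im\tau>0$, the integral
(\ref{S}) converges absolutely, and
\begin{equation}\label{MO}
\cS_{R^\vee}(-1/\tau)=|\tau|^{\ell}\prod_{\alpha\in R}
|n_\alpha\tau|^{\lambda(1+k-\lambda)/k}\;\cS_R(\tau).
\end{equation}}

\rem{1.1} Suppose the long roots of $R$ have square length 2, and let
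$n_G\in\{1,2,3\}$ be the lacing number. The instanton parameter on the
left of (\ref{MO}) is then $e^{2\pi i\tau^\vee}$ with
$\tau^\vee=-1/(n_G\tau)$, as the duality predicts. In particular
(\ref{MO}) relates the odd orthogonal groups to the symplectic ones. The
round sphere is $k=1$, and real physical masses correspond to
$\re\lambda=(1+k)/2$. For $SU(N)$, the residue formula of \cite{SB}
identifies $Z_R$ with Nekrasov's sum over partitions divided by its limit
at $a=\infty$, which is a power of $\prod_j(1-q^j)$. \QED

\rem{1.2} The Proposition shows that $Z_d$ is invariant under $W$, under
$a\to-a$, under $\eps_1\leftrightarrow\eps_2$, and under
$m\to\eps_1+\eps_2-m$. For the third symmetry note that
$s_\alpha a'=a+s\eps_2\alpha^\vee$. For the fourth note that $H$ is stable
under $w\to\eps_1+\eps_2-w$ and has an even number, $2h^\vee
rsn_\alpha/n$, of elements. \QED

\bigskip

We now state the result on the eCS equation behind Theorem~1. Let
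$A\subset V$ be the open alcove on which $\alpha\cdot v+s>0$ for all
$\ha>0$. The affine Weyl group $\hat W=W\ltimes\Z R^\vee$ acts on $v$ and
on $a/k$ in the usual way, and on $u$ through its linear part. Let
$y=(y_0,\dots,y_\ell)$ be the monomials $y^{\ha}$ of the simple affine
roots, so that all $|y_i|<1$ exactly when $v\in A$. For generic $a$ there
is a unique formal solution
\begin{equation}\label{psi}
\psi_a(x,\tau)=z^aq^{-a^2/2k}f_a(y),\qquad f_a\in{\mathbb C}[[y]],\quad f_a(0)=1.
\end{equation}
For $v\in A$ and $a_0\in k\bar A$ define
\begin{gather}
g_R(u,v,\tau)=t^{\ell/2}\int_{a_0+iV}\Omega(a)\,
e^{2\pi t(a-kv)^2/k}f_a(y)f_a(\bar y)\,da,\label{g}\\
\Omega(a)=\prod_{\alpha\in R_+}
\frac{\Upsilon(\alpha\cdot a)\Upsilon(\alpha\cdot a+1)}
{\Upsilon(\alpha\cdot a+\lambda)\Upsilon(\alpha\cdot a+1-\lambda)}.\nonumber
\end{gather}
With $h=t^{-\ell/2}e^{-2\pi ktv^2}$ this says that
\begin{equation}\label{hg}
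h\,g_R=\int\Omega(a)\,\psi_a(x,\tau)\,\psi_a(-\bar x,-\bar\tau)\,da .
\end{equation}
We write $\bar L_R$ for the complex conjugate of $L_R$, with $\lambda$
left unconjugated.

\head{Theorem 2:} {\it Let $k>0$ and $0<\lambda<1$. The integral
(\ref{g}) converges and does not depend on $a_0$. It extends to a
$W$-invariant real analytic function on the complement of the mirrors,
periodic under $\Z R$ in $u$ and under $\Z R^\vee$ in $v$. This function
satisfies $L_R(hg_R)=\bar L_R(hg_R)=0$ and
\begin{equation}\label{gmod}
g_{R^\vee}(-v,u,-1/\tau)=\prod_{\alpha\in R}
|n_\alpha\tau|^{\lambda(1-\lambda)/k}\;g_R(u,v,\tau).
\end{equation}}

For $G=SU(2)$, Theorem~1 is the modular covariance of the Liouville
one-point function on the torus \cite{AGT,HJS}, which has a probabilistic
proof \cite{GKRV}. For $SU(N)$ it was conjectured together with an
explicit integral kernel \cite{HLP,BFHR}. Convergence of the $SU(N)$
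series is studied in \cite{ABT,LF}, and recursions like (\ref{rec}) were
found for these groups in \cite{Po,SB}. Our main concern is with the other
groups, for which those tools are not available and for which the duality
can change the root system. The evidence there has come from expansions in
the mass, of the prepotential \cite{BFFLM} and of the sphere partition
function at second order \cite{DGW}. We know of no earlier proof of
(\ref{MO}) for these groups.

Two ideas in our construction are borrowed. The solutions $\psi_a$ are
known to describe surface defects \cite{AT,Ng}. Pairing holomorphic and
anti-holomorphic solutions so that their monodromies cancel is the
standard device of the conformal bootstrap; see \cite{FG} for related
objects on the torus. The main step of our proof is a Liouville-type
argument. The first non-zero Taylor coefficient in $\lambda$ of a failure
of (\ref{gmod}) would solve two free heat equations on a compact torus,
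and it would grow too slowly to be non-constant. The growth estimate comes
from using the simplest identity of \cite{L}, extended to all $R$, as a
majorant.

Section~2 proves the two theorems, with two lemmas deferred to
Appendix~A. Section~3 gives consequences and lists what is left open.
Appendix~B constructs $\cM_d$ and proves the Proposition.

\section{Derivation}

Throughout, $C$ denotes constants which may change from line to line, and
$\ha[a]=\alpha\cdot a+sk$.

\head{A majorant.} Write the monomials in $y$ as $y^\gamma=z^\nu q^d$.
The equation for $f_a$ is
\begin{equation}\label{feq}
D_af_a=\lambda(\lambda-1)Uf_a,\qquad
D_ay^\gamma=D_a(\gamma)y^\gamma,\quad
D_a(\gamma)=kd+a\cdot\nu+\tfrac12\nu^2 .
\end{equation}
The $y^{\ha}$ correspond to the real roots of the affine Kac-Moody algebra
dual to the untwisted affine algebra of $R$. Let
$\Pi=\prod_{\gamma>0}(1-y^\gamma)^{{\rm mult}\,\gamma}$ be its
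denominator, and let $\rho(\gamma)$ be the linear function equal to
$n_\alpha$ on each simple root $\ha$. By the denominator identity
\cite[\S10.4]{K}, every monomial of $\Pi$ has
$\frac12\nu^2=\rho(\gamma)$.

Let ${\sf D}$ and ${\sf E}$ be the derivations multiplying $y^\gamma$ by
$\nu$ and by $\rho(\gamma)$. Then $\frac12{\sf D}^2\log\Pi=-U$, and
$\frac12{\sf D}^2\Pi={\sf E}\Pi$ gives
$\frac12({\sf D}\log\Pi)^2-{\sf E}\log\Pi=U$. Hence
\begin{equation}\label{ground}
D^\sigma\Pi^{-\sigma}=\sigma(\sigma+1)U\Pi^{-\sigma},\qquad
D^\sigma(\gamma)=\sigma\rho(\gamma)+\tfrac12\nu^2 .
\end{equation}
In type $A$ this is the identity of \cite{L} with $M=0$ and coupling
$-\sigma$. For $\sigma>0$ all series in it have non-negative coefficients.

\head{Lemma 1:} {\it The coefficients of $f_a$ are bounded in modulus by
those of $\Pi^{-\sigma}$ in each of the following cases.

(i) $\re a$ lies in a small neighbourhood of $k\bar A$, and $\sigma$ is
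large enough. The choices are locally uniform in $\lambda\in{\mathbb C}$
and $k>0$.

(ii) $|\lambda|\le\sigma$, and $\re\ha[a]\ge\sigma$ for all simple $\ha$.

\noindent Moreover, if $v\in A$ has distance $\varrho$ from $\partial A$,
then
\begin{equation}\label{Pi}
\Pi(|y|)^{-\sigma}\le e^{C\sigma/t}\bigl(1+1/(t\varrho)\bigr)^{C\sigma},
\end{equation}
with $C$ depending only on $R$.}

\medskip\noindent{\em Proof.} Compare the recursions (\ref{feq}) and
(\ref{ground}). It suffices to have
$|\lambda(\lambda-1)|D^\sigma(\gamma)\le\sigma(\sigma+1)|D_a(\gamma)|$
with $D_a(\gamma)\ne0$ for all $\gamma\ne0$. This is clear in case (ii).

For $\re a\in k\bar A$ the number $kd+\re a\cdot\nu$ is non-negative and
at least $kd-C|\nu|$. So it is at least $\theta(kd-C|\nu|)$ for every
$\theta\in[0,1]$. Since $\nu$ lies in a lattice, a small $\theta>0$ gives
$\re D_a(\gamma)\ge\theta kd+\nu^2/8$, also for nearby $\re a$. Thus
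$D^\sigma(\gamma)\le C\sigma|D_a(\gamma)|$ for $\sigma\ge1$, which proves
(i).

For the finitely many positive roots which vanish somewhere on $\bar A$
we use $(1-e^{-\xi})^{-1}\le1+1/\xi$. The other roots have
$|y^\gamma|\le e^{-t\,{\rm ht}(\gamma)/C}$, and the total multiplicity at
each height is bounded. This gives (\ref{Pi}). \QED

\head{Crossing the walls.} Let $v_0$ be a vertex of $A$. Let
$R_0=\{\alpha:\alpha\cdot v_0\in\Z\}$, with Weyl group $W_0$ and with
those roots positive which are positive on $A-v_0$. Substitute
$x=\tau v_0+\tilde x$ and $a=kv_0+b$, and divide all solutions by
$\tilde z^{kv_0}q^{kv_0^2/2}$. This preserves the differential part of
$L_R$, turns $\psi_a$ into $\tilde z^bq^{-b^2/2k}f_a$, and preserves the
form of (\ref{g}) and (\ref{hg}). When working at $v_0$ we use these
variables and drop the tildes. Put
$$
c(\xi)=\frac{\Gamma(-\xi)}{\Gamma(\lambda-\xi)},\qquad
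B(\xi)=\frac{\sin\pi(\xi-\lambda)}{\sin\pi\xi},\qquad
{\bf c}(b)=\prod_{\alpha\in R_{0,+}}c(\alpha\cdot b),\qquad
\chi_b={\bf c}(b)\psi_a .
$$
For a simple root $\alpha$ of $R_0$, let $T_\alpha^\pm$ continue a
function through the wall $\alpha\cdot v=0$ at points with
$0<\pm\alpha^\vee\!\cdot u<1$, and then compose it with $s_\alpha$.
Clearly $T_\alpha^+T_\alpha^-=1$.

\head{Lemma 2:} {\it Let $\re\lambda>0$ and $b\in iV$.

(a) The function $\psi_a$ continues analytically along every path which
avoids the mirrors and along which $v$ stays in the open star of the
vertex. For regular $b$ and $\xi=\alpha\cdot b$,
\begin{equation}\label{T}
T_\alpha^\pm\chi_b=B(\xi)\,\chi_{s_\alpha b}
-e^{\pm i\pi\xi}\,\frac{\sin\pi\lambda}{\sin\pi\xi}\,\chi_b .
\end{equation}

(b) At the vertex $v_0=0$,
\begin{equation}\label{F}
\sum_{w\in W}\chi_{wa}=c_0\,\delta^\lambda F_a(x,\tau),\qquad
\delta=\prod_{\alpha\in R_+}(z^{-\alpha^\vee/2}-z^{\alpha^\vee/2}),
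\end{equation}
where $F_a$ is $W$-invariant and holomorphic near $x=0$, and its
$q$-expansion converges there for every $\tau$. The constant is
$c_0=\prod_i\Gamma(\lambda)/\Gamma(d_i\lambda)$, with $d_i$ the degrees of
$W$.

(c) These continuations and $F_a$ are $O(e^{C|b|}|q^{-b^2/2k}|)$, locally
uniformly in $x,\tau,\lambda,k$. They are holomorphic in $\lambda$ and
continuous in $k$.}

\head{Lemma 3:} {\it For $\re\lambda>0$ and $a\in iV$ one has
$F_a(0,\tau)=q^{-a^2/2k}Z_R(a,\tau)$.}

\bigskip

The proofs are in Appendix~A. By Barnes' asymptotic expansion of
$\Gamma_2$, the weights $\Omega$ and $\mu_R$ grow at most polynomially in
$\im a$, away from their poles. The function $\Upsilon$ has no zeros in
$0<\re\xi<1+k$. So the three lemmas give all convergence statements in
Theorems 1 and 2, and Cauchy's theorem gives the independence of $a_0$.
They also show that $\cS_R$ is holomorphic in $0<\re\lambda<1+k$, that
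(\ref{g}) is holomorphic in $0<\re\lambda<1$, and that both are continuous
in $k$.

\head{Single-valuedness.} We use the following observation twice. If
$\phi_2(\xi)=\phi(\xi)\phi_2(\xi+k)$ and $\ha$ is simple, then
\begin{equation}\label{inv}
\phi(\ha[a])^{-1}\prod_{\beta\in R_+}\phi_2(\beta\cdot a)\,\phi_2(k-\beta\cdot a)
\quad\mbox{is invariant under }s_{\ha}.
\end{equation}
Indeed, the product runs over the lowest positive affine roots of each
gradient. The reflection permutes those with gradient other than
$\pm\alpha$, and what remains of (\ref{inv}) is
$\phi_2(k+\ha[a])\phi_2(k-\ha[a])$.

The weight $\Omega$ is such a product, with $\phi,\phi_2$ equal to
$$
\omega(\xi)=\frac{\Gamma(\xi+\lambda)\Gamma(\xi+1-\lambda)}{\Gamma(\xi)\Gamma(\xi+1)},
\qquad
\omega_2(\xi)=\frac{\Gamma_2(\xi+\lambda)\Gamma_2(\xi+1-\lambda)}{\Gamma_2(\xi)\Gamma_2(\xi+1)} .
$$
Euler's reflection formula gives
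\begin{equation}\label{omega}
\omega(\xi)B(\xi)=c(\xi)/c(-\xi).
\end{equation}

The function (\ref{g}) is periodic in $u$ under the weight lattice. Extend
it to the other alcoves by $\hat W$-invariance. Consider a point off the
mirrors with $v\in\bar A$. Choose a vertex $v_0$ whose open star contains
$v$, and take $a_0=kv_0$. By Lemma~2 the integral continues real
analytically to a ball around this point. We must show that the
continuation agrees with the invariant extension.

The alcoves meeting the ball are connected by galleries, so it is enough
to cross one wall $\alpha\cdot v=0$. By periodicity we may assume that
$0<\alpha^\vee\!\cdot u<1$ there. In the second factor of (\ref{hg}) the
sign of $u$ is reversed, so we need invariance under
$T_\alpha^+\otimes T_\alpha^-$. Symmetrize the integrand under
$b\to s_\alpha b$. By (\ref{inv}) and (\ref{omega}) it becomes a scalar
multiple of
$$
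\Xi=\frac{\chi_b\otimes\chi_b}{B(\xi)}+\frac{\chi_{s_\alpha b}\otimes\chi_{s_\alpha b}}{B(-\xi)} .
$$
By (\ref{T}) the tensor $(T_\alpha^+\otimes1)\Xi$ is symmetric, so it equals
$(1\otimes T_\alpha^+)\Xi$. Hence $(T_\alpha^+\otimes T_\alpha^-)\Xi=\Xi$.

In the coordinates $u,v,\tau,\bar\tau$ one computes
\begin{equation}\label{hLh}
h^{-1}L_Rh=\frac{k}{2\pi i}\frac{\partial}{\partial\tau}
+\frac{(\nabla_v-\bar\tau\nabla_u)^2}{32\pi^2t^2}-\lambda(\lambda-1)U .
\end{equation}
This operator and its conjugate are $\hat W$-invariant, so they annihilate
$g_R$ everywhere off the mirrors. This proves Theorem~2 except for
(\ref{gmod}).

\head{Modularity up to a constant.} Put $x'=-x/\tau$ and $\tau'=-1/\tau$,
so that $(u',v')=(-v,u)$. From (\ref{wp}), $n_{\alpha^\vee}=1/n_\alpha$,
and the transformation laws of $\wp$ and $E_2$, one gets
\begin{equation}\label{J}
L_{R^\vee}(x',\tau')=\tau^2JL_R(x,\tau)J^{-1},\qquad
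J=(-i\tau)^{\ell/2}e^{-\pi ikx^2/\tau}\prod_{\alpha\in R_+}(-in_\alpha\tau)^{\lambda(1-\lambda)/k}.
\end{equation}
Also $h(x',\tau')=|\tau|^\ell|e^{-\pi ikx^2/\tau}|^2h(x,\tau)$. Therefore
$$
g'(u,v,\tau)=\prod_{\alpha\in R}|n_\alpha\tau|^{\lambda(\lambda-1)/k}\,g_{R^\vee}(-v,u,-1/\tau)
$$
solves the same two equations as $g=g_R$. For each $\tau$ both are
functions on the torus ${\mathbb T}=V/\Z R\times V/\Z R^\vee$. We show in
three steps that they are proportional.

\medskip\noindent{\em Step 1: growth.} Fix $\vartheta>0$ smaller than
$\pi\nu^2/2k$ for all non-zero $\nu$ in the lattices dual to $\Z R$ and
$\Z R^\vee$. Fix $v_*\in A$, and in (\ref{g}) take
$a_0=k[(1-\epsilon)v+\epsilon v_*]$. For $\sigma$ small compared with
$\epsilon$ we have $\re\ha[a]\ge2\sigma$ for all simple $\ha$. Then
(\ref{g}) is defined and holomorphic for $|\lambda|\le\sigma$, and it equals
$(k/2)^{\ell/2}$ at $\lambda=0$. By Lemma~1(ii) and (\ref{Pi}),
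$$
|g|\le C'(1+1/t)^{C'}\,e^{C\epsilon^2t+C\sigma/t}\bigl(1+1/(t\varrho)\bigr)^{C\sigma},
$$
where $C$ does not depend on $\epsilon$ or $\sigma$. The same applies to
$R^\vee$. We choose $\epsilon$ and then $\sigma$ small. Then
$\sup_{|\lambda|\le\sigma}(|g|+|g'|)$ lies in $L^3({\mathbb T})$, locally
uniformly in $\tau$, and for $\tau=it$ its norm is
$O(e^{\vartheta(t+1/t)})$.

Let $\kappa(\lambda)$ be the ratio of the mean values of $g'$ and $g$ over
${\mathbb T}$ at $\tau=i$. It is holomorphic near $0$, with $\kappa(0)=1$.
Suppose that $g'-\kappa g$ is not identically zero, and let $E$ be its
first non-zero Taylor coefficient in $\lambda$. By Cauchy's estimate $E$
obeys the same $L^3$ bounds. Off the mirrors the two equations hold for
small $\lambda>0$, hence in the sense of distributions for all small
$\lambda$. The potential term vanishes at $\lambda=0$. So, off the mirrors,
$hE$ is annihilated by the free operator
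$P=4\pi ik\,\partial_\tau+\nabla_x^2$ and by $\bar P$.

\medskip\noindent{\em Step 2: removing the mirrors.} Consider a point lying
on exactly one mirror. The free part of (\ref{hLh}) is invariant under
translations of $(u,v)$, so we may take the mirror to be $x_1=0$ in
orthonormal coordinates. The distribution $P(hE)$ is supported there. Test
it against $x_1^j\bar x_1^{\,l}\phi(x_1/\epsilon)$, with $\phi$ a cutoff
equal to 1 near 0, times a test function of the other variables. The result
does not depend on $\epsilon$. By H\"older's inequality it is
$O(\epsilon^{j+l-2+4/3})$, so it vanishes if $j+l\ge1$. Thus
$P(hE)=\delta_0(x_1)\otimes e_1$, and likewise
$\bar P(hE)=\delta_0(x_1)\otimes e_2$, where $\delta_0$ is the Dirac mass.

Now compare the coefficients of $\bar\partial_1^2\delta_0$ and of
$\partial_1^2\delta_0$ in $\bar PP(hE)=P\bar P(hE)$. This gives
$e_1=e_2=0$. Intersections of mirrors have real codimension at least four,
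and cutting off an $\epsilon$-neighbourhood of them makes an error
$O(\epsilon^{-2+8/3})$. So both free equations hold everywhere.

\medskip\noindent{\em Step 3: Fourier modes.} By (\ref{hLh}) at $\lambda=0$
and its conjugate, the coefficient of $e^{2\pi i(\nu\cdot u+\nu'\cdot v)}$
in $E$ is a constant multiple of
$$
\exp\Bigl(\frac{\pi|\nu'-\tau\nu|^2}{2kt}\Bigr).
$$
For $\tau=it$ the exponent is $(\pi/2k)(\nu^2t+\nu'^2/t)$. Letting
$t\to\infty$ and $t\to0$, we see from the choice of $\vartheta$ that only
$\nu=\nu'=0$ can occur. So $E$ is constant. Its mean value at $\tau=i$ is
zero, which is a contradiction. We conclude that
\begin{equation}\label{kappa}
g'=\kappa(\lambda)\,g
\end{equation}
for small $\lambda$. By analytic continuation this holds for
$0<\re\lambda<1$, with $\kappa$ meromorphic.

\head{Passage to the sphere.} Let $\lambda>0$ be small, and work at the
vertex $0$ with $a_0=0$. Restrict to points where $v$ lies in the alcove of
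$R$ and $u$ in that of $R^\vee$. There both sides of (\ref{kappa}) are given
by integrals (\ref{hg}). Treating the holomorphic and anti-holomorphic
variables as independent, we obtain
\begin{multline}\label{pol}
\int\Omega^\vee(a)\,\psi^\vee_a(-x_1/\tau_1,-1/\tau_1)\,\psi^\vee_a(x_2/\tau_2,-1/\tau_2)\,da\\
=\kappa\,J(x_1,\tau_1)J(x_2,\tau_2)\int\Omega(a)\,\psi_a(x_1,\tau_1)\,\psi_a(x_2,\tau_2)\,da .
\end{multline}
Here $x_1,x_2\in V_{\mathbb C}$, and $\vee$ marks objects belonging to
$R^\vee$.

Near $x=0$ the operator $T_\alpha^+$ acts on functions on the tube where
$\im x$ lies in the positive chamber. It continues them along the path from
$x$ to $s_\alpha x$ which makes a clockwise half turn around the mirror. For
our points $x_1$, the multiple $\zeta x_1$ stays in this tube while $\zeta$
runs along the segment from $1$ to $-1/\tau_1$. Multiplication by $\zeta$
commutes with $W$ and preserves the mirrors through $0$. Hence the operators
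$T_\alpha^+$ for $R$ and for $R^\vee$ act in the same way on the first
variable in (\ref{pol}). They commute with $J$.

By (\ref{T}) the $T_\alpha^+$ act on the $\chi_{wa}$ as Demazure-Lusztig
operators with eigenvalues $e^{-i\pi\lambda}$ and $-e^{i\pi\lambda}$. The
formula for the Hecke symmetrizer \cite[\S5.5]{M} reads
$$
\sum_{w\in W}e^{i\pi\lambda(|R_+|-l(w))}\,T^+_w\chi_a
=\prod_{\alpha\in R_+}B(\alpha\cdot a)\sum_{w\in W}\chi_{wa},
$$
where $l(w)$ is the length. From (\ref{omega}) and the functional equation
of $\Gamma_2$,
$$
\Omega(a)\prod_{\alpha\in R_+}B(\alpha\cdot a)=\mu_R(a)\,{\bf c}(a)^2 .
$$
Apply the symmetrizer to the first variable in (\ref{pol}), average the
integrand over $W$, and use (\ref{F}) twice. The integral on the right
becomes $c_0^2|W|^{-1}\delta(x_1)^\lambda\delta(x_2)^\lambda\,{\cal G}_R$,
where
$$
{\cal G}_R(x_1,\tau_1;x_2,\tau_2)=\int_{iV}\mu_R(a)F_a(x_1,\tau_1)F_a(x_2,\tau_2)\,da .
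$$
The same happens on the left, with the same constant. After dividing by the
factors $\delta^\lambda$, whose phases $e^{\pm i\pi\lambda|R_+|/2}$ cancel,
we get
\begin{gather}
{\cal G}_{R^\vee}\Bigl(-\frac{x_1}{\tau_1},-\frac1{\tau_1};\frac{x_2}{\tau_2},-\frac1{\tau_2}\Bigr)
=\kappa\,j(x_1,\tau_1)\,j(x_2,\tau_2)\,{\cal G}_R(x_1,\tau_1;x_2,\tau_2),\label{G}\\
j(x,\tau)=J(x,\tau)\prod_{\alpha\in R_+}
\Bigl(\frac{-i\sin(\pi\alpha^\vee\!\cdot x)}{\sin(\pi\alpha\cdot x/\tau)}\Bigr)^\lambda.\nonumber
\end{gather}
Both sides are holomorphic at $x_1=x_2=0$, and
$$
j(0,\tau)=(-i\tau)^{\ell/2}\prod_{\alpha\in R_+}(-in_\alpha\tau)^{\lambda(1+k-\lambda)/k}.
$$
Set $x_1=x_2=0$ and $\tau_2=-\bar\tau_1$. By Lemma~3 we obtain (\ref{MO})
with an extra factor $\kappa$ on the right.

\head{The constant.} Write $\kappa=\kappa_k(\lambda)$. The last identity
extends it meromorphically to $0<\re\lambda<1+k$. For real $\lambda$ the
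integrand of (\ref{S}) is non-negative, since $Z_d$ is real and even in
$a$. So $\kappa_k$ is finite and continuous on $(0,1+k)$. It has three
symmetries.

First, $g$ and $g'$ are invariant under $\lambda\to1-\lambda$, so
$\kappa_k(\lambda)=\kappa_k(1-\lambda)$ on $(0,1)$. Second, $\mu_R$ and
$Z_R$ are invariant under $\lambda\to1+k-\lambda$, and hence so is
$\kappa_k$. Third, by Remark~1.2 the substitution
$(a,k,\lambda)\to(a/k,1/k,\lambda/k)$ preserves $Z_R$. It also preserves the
Gaussian in (\ref{S}) and the exponent in (\ref{MO}). It multiplies
$\Upsilon$ by the exponential of a quadratic polynomial, and therefore
multiplies $\mu_R\,da$ and $\mu_{R^\vee}da$ by one and the same constant.
So $\kappa_k(\lambda)=\kappa_{1/k}(\lambda/k)$, and the first symmetry gives
$\kappa_k(\lambda)=\kappa_k(k-\lambda)$ on $(0,k)$.

Combining these we find
$$
\kappa_k(\lambda+k)=\kappa_k(\lambda)\quad(0<\lambda<1),\qquad
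\kappa_k(\lambda+1)=\kappa_k(\lambda)\quad(0<\lambda<k).
$$
Thus $\kappa_k$ is invariant under the rotation by $k$ of the circle
${\mathbb R}/(1+k)\Z$, away from the point $0$. For irrational $k$ the
orbits are dense, so $\kappa_k$ is constant and equal to $\kappa_k(0)=1$.
This proves (\ref{MO}) and (\ref{gmod}) for irrational $k$. Continuity in
$k$ completes the proofs of Theorems 1 and 2. \QED

\section{Conclusions}

Eq.~(\ref{G}) with $\kappa=1$ holds for $0<\re\lambda<1+k$ by analytic
continuation. It implies that the holomorphic instanton partition functions
of $G$ and of its dual are themselves related, by an operator which does not
depend on $\tau$.

\head{Corollary:} {\it Let $k>0$ and $0<\lambda<1+k$. There is a unique
unitary operator from $L^2(iV,\mu_R)^W$ to $L^2(iV,\mu_{R^\vee})^W$ which
maps $a\mapsto j(x,\tau)F_a(x,\tau)$ to $a\mapsto F^\vee_a(-x/\tau,-1/\tau)$
for all $\tau$ and all small $x$.}

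\medskip\noindent{\em Proof.} The recursion (\ref{K}) below shows that
$\overline{F_a(x,\tau)}=F_a(\bar x,-\bar\tau)$ for $a\in iV$, and $j$ has
the same property. So (\ref{G}) says that the two families have the same
scalar products. It remains to show that each spans a dense subspace.

Suppose $f\ne0$ is orthogonal to all $F_a(x,\tau)$, and let $e$ be the
infimum of $-a^2/2k$ on its support. Insert the $q$-expansion of $F_a$. The
scalar product becomes the Laplace transform in $\tau$ of a measure on
$[e,\infty)$, and this measure must vanish. Only the leading coefficient,
the Heckman-Opdam function $F^0_a(x)$, contributes on $[e,e+n)$. Hence
$\int_{-a^2/2k<e+n}\bar f\,\mu_R\,F^0_a(x)\,da=0$ for small $x$. Apply the
commuting Heckman-Opdam operators and set $x=0$. Then all $W$-invariant
moments of $\bar f\mu_R$ on this ball vanish, contradicting the choice of
$e$. \QED

\bigskip

The logarithm of the factor in (\ref{MO}) is quadratic in the mass and
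harmonic in $\tau$. So at $k=\lambda=1$ the functions
$t^2\partial_\tau\partial_{\bar\tau}\partial_\lambda^2\log\cS_R$ and
$\partial_\lambda^4\log\cS_R$ are exactly invariant under
$(R,\tau)\to(R^\vee,-1/\tau)$. These are the integrated correlators of
${\cal N}=4$ Yang-Mills theory; see \cite{DGW} and the references there.

Two questions are not settled here. We have not computed the kernel of the
operator in the Corollary, which is expected to be the partition function of
the three-dimensional theory $T[G]$ \cite{HLP}. Nor have we compared
(\ref{Zd}) with the ADHM contour integrals used for orthogonal and
symplectic groups. We expect these to differ from $Z_R$ only by a factor
independent of $a$, as happens for $SU(N)$.

\section*{Appendix A: Series solutions. Details}

\noindent{\bf A.1 Proof of Lemma 2.} At the vertex $v_0$ we have
$U=U_0+\sum_{d>0}q^dU_d$, with $d$ in a discrete set. Here $U_0$ is the
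trigonometric potential of $R_0$, and each $U_d$ is a $W_0$-invariant
exponential polynomial without constant term. We use three results of
Heckman-Opdam theory for the root system $R_0^\vee$ with multiplicity
$\lambda$.

\medskip\noindent(H1) The Harish-Chandra series $\varphi_b=z^b(1+\cdots)$
solves
$$
\bigl[-\nabla_x^2/8\pi^2-\lambda(\lambda-1)U_0\bigr]\varphi_b=\tfrac12b^2\varphi_b
$$
for $\im x$ in the positive chamber. It continues along all paths avoiding
$\alpha^\vee\!\cdot x\in\Z$, and it is meromorphic in $b$ with poles only on
$\alpha\cdot b\in\Z$, $\alpha\in R_0$. The connection coefficients across a
wall are those of rank one, where
$\varphi=y^{\xi/2}(1-y)^\lambda{}_2F_1(\lambda,\lambda+\xi;1+\xi;y)$. Thus
$\chi^0_b={\bf c}(b)\varphi_b$ satisfies (\ref{T}). See
\cite[Part I, Ch.~4]{HS}.

\medskip\noindent(H2) One has $\sum_w\chi^0_{wb}=c_0\delta^\lambda F^0_b$,
with $c_0$ and $\delta$ formed for $R_0$. The function $F^0_b$ is invariant
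and holomorphic on a fixed neighbourhood of $x=0$. It is entire in $b$,
holomorphic in $\re\lambda>0$, and $F^0_b(0)=1$ \cite{HS,O}.

\medskip\noindent(H3) For an invariant exponential polynomial $p$ with
exponents in the weight lattice of $R_0^\vee$, there is a finite expansion
$pF^0_b=\sum_\nu P^p_\nu(b)F^0_{b+\nu}$. The coefficients are rational and
satisfy $P^p_{w\nu}(wb)=P^p_\nu(b)$ \cite{Ch,Ca}. Separating exponents gives
the same expansion for $\chi^0_b$.

\medskip

Put $K_{0,\nu}=1$ for $\nu=0$ and $K_{0,\nu}=0$ otherwise, and for $d>0$
define
\begin{equation}\label{K}
(kd+b\cdot\nu+\tfrac12\nu^2)K_{d,\nu}(b)
=\lambda(\lambda-1)\sum_{d'>0}\sum_{\nu'}P^{U_{d'}}_{\nu-\nu'}(b+\nu')\,K_{d-d',\nu'}(b).
\end{equation}
For each $d$ only finitely many $\nu$ occur, and
$K_{d,w\nu}(wb)=K_{d,\nu}(b)$. By uniqueness of formal solutions for generic
$b$,
\begin{equation}\label{exp}
\chi_b=q^{-b^2/2k}\sum_dq^d\sum_\nu K_{d,\nu}(b)\,\chi^0_{b+\nu}.
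\end{equation}
The coefficients in (\ref{T}) have period 1 in $\xi$. Hence each partial sum
of (\ref{exp}) in $d$ continues along the paths in (a) and satisfies
(\ref{T}). At $v_0=0$ the partial sums also satisfy (\ref{F}), with
\begin{equation}\label{Fexp}
F_a=q^{-a^2/2k}\sum_dq^d\sum_\nu K_{d,\nu}(a)F^0_{a+\nu}.
\end{equation}

It remains to prove convergence and the bounds. Let $|\re b|$ be small, and
consider a small ball off the mirrors reached by a given path. Where $v$
lies in an open alcove, the continued partial sum is a linear combination of
reflected partial sums of the series with parameters $wb$. The coefficients
do not depend on where the sum is cut off. After multiplication by a power
of $\prod_{\alpha\in R_{0,+}}\alpha\cdot b$ they are holomorphic and
$O(e^{C|b|})$. With this factor included, Lemma~1(i) bounds all partial sums
by
$$
Ce^{C|b|}\,|q^{-b^2/2k}|\,\varrho^{-C},
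$$
where $\varrho$ is the distance from $v$ to the walls. The same bound holds
near $x=0$ for the partial sums of (\ref{Fexp}).

The logarithm of the modulus of a holomorphic function is subharmonic, and
$\log\varrho$ is locally integrable. So the mean value inequality in $x$
removes the factor $\varrho^{-C}$ on a smaller ball. Vitali's theorem now
gives convergence. Finally, on the initial alcove both $\psi_a$ and the
symmetric sum (\ref{F}) are regular along $\alpha\cdot b=0$, and hence so
are their continuations. We may therefore divide out the power of
$\prod\alpha\cdot b$ by Cauchy's estimate. All estimates are locally uniform
in $\tau,\lambda,k$. \QED

\head{A.2 Proof of Lemma 3.} By (\ref{Fexp}),
$F_a(0,\tau)=q^{-a^2/2k}Z'(a,\tau)$ with $Z'=\sum q^dK_{d,\nu}(a)$. We check
that $Z'$ has the properties listed in the Proposition. By continuity we may
assume that $k$ is irrational and that $\lambda$ is not real.

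The coefficients of $Z'$ are rational. Along a generic ray
$z^{-a}\varphi_a\to1$ termwise and ${\bf c}(a)/{\bf c}(a+\nu)\to1$. So
$P^p_\nu$ tends to the coefficient of $z^\nu$ in $p$. Since $U_d$ has no
constant term, (\ref{K}) gives $K_{d,\nu}\to0$ for $d>0$, by induction on
$d$.

By (\ref{F}) and (\ref{feq}), all poles of $Z'$ lie on real hyperplanes. To
study them, let ${\bf C}(a)$ be the product in (\ref{inv}) with $\phi=c$ and
$\phi_2(\xi)=\Gamma_2(\lambda+k-\xi)/\Gamma_2(k-\xi)$. It is holomorphic
near $k\bar A$ and has no poles along real hyperplanes. At each vertex
${\bf C}/{\bf c}$ is $W_0$-invariant, and at the vertex $0$ this ratio is
$$
{\bf C}_+(a)=\prod_{\beta\in R}\frac{\Gamma_2(\lambda+\beta\cdot a)}{\Gamma_2(\beta\cdot a)} .
$$
Put $\Phi_a={\bf C}(a)\psi_a$. We claim the following, termwise in $y$.

\medskip\noindent$(*)$ {\it The series $\Phi_a$ has no pole along any real
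hyperplane $X$. If $X$ is given by $\ha[a]=-r$ with $r\in\Z$, then
$\Phi_a+\Phi_{s_{\ha}a}=0$ on $X$.}

\medskip

We first note a transfer principle. Fix a vertex, and suppose that $X$ is not
of the form $\beta\cdot b\in\Z$ with $\beta\in R_0$. At a generic point of
$X$ the $\chi^0_{b+\nu}$ are regular and have non-zero leading terms. By
(\ref{exp}), $(*)$ is then equivalent to a statement about the coefficients
$({\bf C}/{\bf c})K_{d,\nu}$. For the second part of $(*)$ this uses that
$s_{\ha}a-a=r\alpha^\vee$ is a lattice vector. These coefficients are
$W_0$-equivariant. So $(*)$ holds for $X$ if and only if it holds for $wX$,
$w\in W_0$.

Suppose $X$ is not of the form $\ha[a]\in\Z$. Then the principle applies to
its whole $\hat W$-orbit. Some member of the orbit meets $k\bar A$, and there
$\Phi_a$ is regular by Lemma~1.

Next let $X$ be given by $\xi:=\ha[a]=-r$ with $\ha$ simple. Since $(*)$
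will be proved for $X$ and $s_{\ha}X$ together, we may take $r\ge0$. For
$r=0$, $\psi_a$ is regular and ${\bf C}$ vanishes. Let $r\ge1$. As $k$ is
irrational, the only denominator $D_a(\gamma)$ vanishing on $X$ is the one
with $y^\gamma=(y^{\ha})^r$, and none vanishes on $s_{\ha}X$. So $\psi_a$
has at most a simple pole on $X$. Its residue is a formal solution, hence a
multiple of $\psi_{s_{\ha}a}$. The multiple is the same as in rank one,
because only powers of $y^{\ha}$ enter. In rank one
$c(\xi)\varphi_\xi+c(-\xi)\varphi_{-\xi}$ is entire in $\xi$. Therefore
$c(\xi)\psi_a+c(-\xi)\psi_{s_{\ha}a}$ is regular along $X$, and each of its
two terms has at most a simple pole. Since ${\bf C}/c(\xi)$ is
$s_{\ha}$-invariant and vanishes on $X$, $(*)$ follows.

Finally let $\ha>0$ be non-simple. Some simple reflection $s_i$ lowers its
height. Choose a node $j\ne i$ in the support of $\ha$, and take the vertex
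opposite to the $j$-th wall. Then $s_i\in W_0$ and the transfer principle
applies. Induction on the height completes the proof of $(*)$.

Now sum $(*)$ over $W$, divide by $\delta^\lambda$, and continue each
$q$-coefficient to $x=0$. We find that ${\cal Z}(a)={\bf C}_+(a)q^{-a^2/2k}Z'(a,\tau)$
has no poles along real hyperplanes, and that
\begin{equation}\label{odd}
{\cal Z}(a)+{\cal Z}(s_{\ha}a)=0\quad\mbox{ if }\ha[a]\in\Z .
\end{equation}
Thus poles of $Z'$ can only lie at zeros of ${\bf C}_+$, that is, on
$\eta=\alpha\cdot a+r+sk=0$ with $r,s\ge0$. The case $r=s=0$ was excluded in
A.1, and the other zeros are simple. If $r=0$ or $s=0$, then (\ref{odd}) and
$W$-invariance give ${\cal Z}=0$, so there is no pole.

For $r,s\ge1$ we have $s_{\ha}a=a'$ and
$q^{-a'^2/2k}=q^{-a^2/2k}q^{rsn_\alpha}$ on $\eta=0$. The identity
$\Gamma_2(\xi+1)\Gamma_2(\xi+k)=\xi\,\Gamma_2(\xi)\Gamma_2(\xi+1+k)$ and
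(\ref{H}) give, for a variable $\theta$,
$$
\prod_{\beta\in R}\frac{\Gamma_2(\theta+\beta\cdot a')}{\Gamma_2(\theta+\beta\cdot a)}
=\prod_{w\in H}(\theta-w).
$$
At $\theta=0$ the only singular factor is $\Gamma_2(\theta+\alpha\cdot a)$.
Hence
$$
\lim_{\eta\to0}\frac{\eta\,{\bf C}_+(a')}{{\bf C}_+(a)}
=\frac{\prod_{w\in H}(\lambda-w)}{\prod_{w\in H,\,w\neq0}(-w)},
$$
and (\ref{odd}) becomes (\ref{rec}). \QED

\section*{Appendix B: Proof of the Proposition}

Uniqueness is immediate. At the first order where two solutions differ,
their difference is a polynomial in $a$ tending to zero along generic rays.
To show that (\ref{Zd}) is a solution, we regard instantons as rational
curves in the affine Grassmannian, following \cite{At,Br}, and we adapt
Givental's recursion \cite{Gi} to the logarithmic tangent bundle.

\head{B.1 The spaces.} The variety ${\rm Bun}_d$ classifies $G$-bundles on
$\PP^1\times\PP^1$ of charge $d$, trivialized on the two lines at infinity
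\cite{BFG}. We let the first factor degenerate. Let $\Sigma$ be a connected
nodal curve of genus zero with a smooth marked point $p$. Let ${\cal P}$ be a
$G$-bundle of charge $d$ on $\Sigma\times\PP^1$, trivialized on
$D=(p\times\PP^1)\cup(\Sigma\times\infty)$. Denote by $\cF_d$ the stack of
such data in which every component of $\Sigma$ of charge zero has at least
three special points. For $\cM_d$ we add a map $\Sigma\to\PP^1$ of degree
one which is an isomorphism over a neighbourhood of $\infty$ and sends $p$ to
$\infty$, and we impose stability only on the components it contracts. The
locus in $\cM_d$ where $\Sigma$ is smooth is ${\rm Bun}_d$.

Since $H^1(\Sigma,{\cal O})=0$, the bundle is trivial on $\Sigma\times\zeta$
for all but finitely many $\zeta$. On these curves neither
${\rm ad}\,{\cal P}(-D)$ nor its Serre dual has sections. So
${\rm ad}\,{\cal P}(-D)$ has cohomology only in degree one. Both stacks are
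therefore smooth over the corresponding stacks of curves. In particular they
are smooth, and the nodal curves form a normal crossing divisor.

The exceptional values of $\zeta$ support the divisor cut out by the
determinant of the cohomology of ${\rm ad}\,{\cal P}(-p)$ along $\Sigma$,
which is defined in families. Indeed, a self-dual bundle which is non-trivial
on $\Sigma$ has a non-zero section vanishing at $p$, as one sees by looking at
an outermost component on which it is non-trivial. Off this divisor the
framing along $p$ trivializes ${\cal P}$ canonically. So ${\cal P}$ is the
same as a map of degree $d$ from $\Sigma$ to the fibre of the
Beilinson-Drinfeld Grassmannian over the divisor, sending $p$ to the base
point. Our stability condition is that of stable maps, so both stacks are
Deligne-Mumford.

In this way $\cF_d$ becomes a closed substack of the relative space of stable
maps. The Grassmannian is ind-projective over its base \cite{Zh}, and $\cF_d$
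is the closure of its locus of smooth curves, which is a quotient of
${\rm Bun}_d$ and hence of finite type. Therefore $\cF_d$ is proper over a
symmetric power of the affine line, on which $G$ acts trivially.

\head{B.2 Localization.} Let $\eps_1,\eps_2$ be the tangent weights at the
origin, and write $c_m=\prod(w_j-m)$. For $d\ge1$, the fixed locus of the
first rotation in $\cM_d$ is $\cF_d$, the curve being attached at
$0\in\PP^1$. The two normal directions move the point of attachment and smooth
the node. Their weights are $\eps_1$ and $\eps_1-\Psi$, where $\Psi$ is the
cotangent class at $p$. In the logarithmic tangent bundle the second weight is
replaced by zero. Thus
\begin{equation}\label{ZF}
Z_d=\frac{m(m-\eps_1)}{\eps_1}\int_{\cF_d}\frac{c_m(T^{\log}\cF_d)}{\eps_1-\Psi}.
\end{equation}

The fixed points of the remaining torus are invariant stable maps to the affine
Grassmannian at $\zeta=0$. There the fixed points and the invariant curves are
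isolated. The curves through the base point correspond to the $\ha=(\alpha,s)$
with $s\ge1$, and have degree $sn_\alpha/n$ and tangent weight
$\alpha\cdot a+s\eps_2$. So the fixed components are indexed by trees, as in
\cite{Ko}. If $p$ lies on a contracted component, then $\Psi$ is nilpotent. If
$p$ lies on an $r$-fold cover of the curve $\ha$, then $\eps_1-\Psi=\eta/r$.

As a function of $\eps_1$, the denominator of (\ref{ZF}) is therefore a power
of $\eps_1$ times a product of distinct forms $\eta$. By properness, the
coefficients of its expansion at $\eps_1=\infty$ are polynomial in $a$. Hence
so is the numerator, and the poles are as stated.

Along a generic ray all factors in the localization formula stay bounded, and
in each term one factor tends to zero. This is $r/\eta$ if $p$ lies on a cover.
Otherwise it is the factor $-m/({\rm smoothing\ weight})$ of a node joining the
contracted part containing $p$ to a cover. So $Z_d\to0$.

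It remains to compute the residue. Let $p$ lie on an $r$-fold cover $\Sigma_1$
of the curve $\ha$, with second fixed point $p'$. On $\eta=0$ the tangent
weight at $p'$ is $\eps_1$. A representative of $s_{\ha}$ in the loop group
moves the base point to the image of $p'$ and replaces $a$ by $s_{\ha}a=a'$.
Apply the holomorphic Lefschetz formula on $\Sigma_1\times\PP^1$, and compare
with the bundle that is constant along $\Sigma_1$, whose contribution is zero.
The two differ only at the fixed point $(p',0)$. This shows that (\ref{H}) is
the character of $H^1(\Sigma_1\times\PP^1,{\rm ad}\,{\cal P}(-D))$. The roots
$\beta=\pm\alpha$ contribute the weights $i\eps_1+j\eps_2$ with $-r<i\le r$ and
$-s<j\le s$, and the other weights depend on $a$. So $0$ occurs once.

For a general tree, the character of $H^1$ is the sum of the analogous
characters of its edges. Thus the part of the tree beyond $p'$ contributes as a
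tree for $\cF_{d'}$, $d'=d-rsn_\alpha/n$, with $a$ replaced by $a'$. Put
$\Theta=\prod_{w\in H,\,w\ne0}(w-m)/w$. If $d'=0$, the automorphisms of
$(\Sigma_1,p)$ remove the weights $0$ and $\eps_1$ from $H$, and the
contribution is $\Theta\,\eps_1/(\eps_1-m)$. If $d'>0$, only the weight $0$ is
removed, and the node at $p'$ gives a factor $-m/(\eps_1-\Psi')$. By (\ref{ZF})
the sum of these contributions is $\Theta\,Z_{d'}(a')\,\eps_1/(\eps_1-m)$.

In both cases the deck transformations of $\Sigma_1$ give a factor $1/r$, which
cancels the $r$ in $r/\eta$. Multiplying by the prefactor in (\ref{ZF}) we
obtain $\eta Z_d=-m\,\Theta\,Z_{d'}(a')$ on $\eta=0$. This is (\ref{rec}). \QED

\end{document}
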